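\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\kk{\mathbf{k}}
\newcommand\cC{\mathcal{C}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cV{\mathcal{V}}
\newcommand\cU{\mathcal{U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\title[Rigid categorifications of orthogonal polynomials]{Rigid categorifications of orthogonal polynomials and the Weyl character formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

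\begin{document}

\begin{abstract}
We prove that a semisimple rigid monoidal category of moderate growth, with Cartan products and unique highest weight vectors, has the fusion rules of a connected reductive group. No root system, braiding or fiber functor is assumed, and the characteristic is arbitrary. The only orthogonal polynomials categorified in this way are therefore the Weyl characters. The hypothesis on highest weight vectors is automatic for braided categories, and for unitary categories in one variable.
\end{abstract}

\maketitle

\section{Introduction}

The simple objects of a semisimple monoidal category are orthonormal for the form $\dim\Hom$. When the Grothendieck ring is a polynomial ring and their classes are monic, they form a family of orthogonal polynomials. Representations of $sl(2)$ give the Chebyshev polynomials of the second kind in this way. Other semisimple Lie algebras give their analogues in several variables, the Weyl characters.

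Khovanov and Sazdanovi\'c \cite{KS} found a second categorification of the Chebyshev polynomials, as part of a program of lifting inner products on $\Z[x]$ to monoidal categories. It comes from a frozen Temperley--Lieb category, in which zigzags vanish and duals are lost. One would like to know which orthogonal polynomials can be lifted while keeping duals and semisimplicity. The ring alone says little here, since there are infinitely many families with nonnegative integer structure constants already in one variable.

In this paper we answer the question for categories with a highest weight theory. We ask that the simple objects be labelled by a monoid, that $V_\lambda\otimes V_\mu$ equal $V_{\lambda+\mu}$ plus lower terms, and that tensor powers grow at most exponentially. These conditions alone produce formal characters and a finite reflection group (Theorem~\ref{thm-W}). We then add a condition which says, without reference to vectors, that a generic simple object has only one highest weight vector. It forces the Weyl character formula, so that the category has the fusion rules of a connected reductive group (Theorem~\ref{thm-main}). Thus the Killing--Cartan classification holds for these categories at the level of Grothendieck rings.

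Earlier recognition theorems start from more structure. Deligne \cite{De} assumes a symmetric braiding. Rosso \cite{Ro} and Andruskiewitsch--Schneider \cite{AS} obtain Cartan matrices from growth conditions, but start from a Hopf algebra with a diagonal braiding. Fr\"ohlich--Kerler \cite{FK}, Kazhdan--Wenzl \cite{KW}, Tuba--Wenzl \cite{TW} and Etingof--Ostrik \cite[Appendix]{EO} take the fusion rules of a given group as input and determine the category. Kazhdan--Larsen--Varshavsky \cite{KLV} recover the root datum from fusion rules already known to come from a group. In our theorem the fusion rules are the conclusion. We do not classify the associativity constraints.

In Section~\ref{sec-more} we show that the condition on highest weight vectors always holds for braided categories, and in one variable for unitary categories and for those of transcendental dimension. We do not know whether it can be dropped in general.

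\section{Background and motivation}

\subsection{Tensor categories and Grothendieck rings}

Fix an algebraically closed field $\kk$. A \emph{tensor category} $\cC$ will mean a semisimple rigid $\kk$-linear monoidal category with simple unit and finite-dimensional hom spaces. We suppress associators. The left and right duals of an object $X$ are isomorphic \cite[Section 4.8]{EGNO}, and we write $X^*$ for both. The Grothendieck ring $K=K_0(\cC)$ carries the form $(X,Y)=\dim\Hom(X,Y)$, and
\[
(XY,Z)=(Y,X^*Z)=(X,ZY^*).
\]
The category has \emph{moderate growth} if for each $X$ the length $\len (X^{\otimes n})$ grows at most exponentially in $n$. Unitary categories, that is, rigid $C^*$-tensor categories, have this property, since length is bounded by dimension.

\subsection{The Cartan rule and Chebyshev polynomials}

Let $P\cong\Z^r$ be a lattice with finitely generated submonoids $P_+$ and $Q_+$, such that $P_+$ generates the group $P$ and $Q_+\cap -Q_+=0$. Write $\mu\le\lambda$ if $\lambda-\mu\in Q_+$. We require that only finitely many elements of $P_+$ lie below any given one.

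\begin{defn}
A tensor category satisfies the \emph{Cartan rule} if, for some such data, its simple objects can be labelled $V_\lambda$, $\lambda\in P_+$, so that $V_0$ is the unit and
\[
V_\lambda\otimes V_\mu\ \cong\ V_{\lambda+\mu}\oplus(\text{a sum of objects $V_\nu$ with $\nu<\lambda+\mu$}).
\]
\end{defn}

This is a condition on $K$ and its basis only. For $P_+=\N^r$ it makes the $[V_\lambda]$ monic orthogonal polynomials in $r$ variables. Representations of a connected complex reductive group satisfy it, with $P_+$ the dominant weights and $Q_+$ generated by the simple roots.

For $P_+=Q_+=\N$, consider polynomials given by a recurrence
\begin{equation}\label{eq-rec}
xp_n=p_{n+1}+b_np_n+p_{n-1},\qquad p_{-1}=0,\quad p_0=1,\quad b_0=0.
\end{equation}
The group $SL(2)$ has all $b_n=0$ and gives the Chebyshev polynomials of the second kind $\cU_n(x)$, normalized by $\cU_n(2\cos\theta)=\sin((n+1)\theta)/\sin\theta$. The group $SO(3)$ has $b_n=1$ for $n>0$ and gives $\cU_n(x-1)+\cU_{n-1}(x-1)$, the shifted Chebyshev polynomials of the fourth kind. By a theorem of Askey \cite{As}, every nondecreasing sequence of integers $b_n$ gives a basis with nonnegative integer structure constants. Any obstruction to categorifying these other bases has to come from morphisms.

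We say that a statement holds \emph{for $\lambda\gg0$} if it holds for all $\lambda$ in some translate of $P_+$. Any finitely many translates contain a common one. Call $\nu\in P_+$ \emph{interior} if it lies in the interior of the cone $\R_{\ge0}P_+$. A multiple of such a $\nu$ involves every generator of $P_+$, so each sequence $n\nu+\eta$, $\eta\in P$, eventually enters every translate of $P_+$.

Fix a linear form $\xi:P\to\R$, the \emph{height}, which is positive on $Q_+\setminus 0$ and takes algebraically independent values on a basis of $P$. It is injective, and $Q_+$ has finitely many elements below any given height. For a formal sum $f$ of monomials $e^\mu$ we write $f[\mu]$ for the coefficient of $e^\mu$. The \emph{top term} of $f$ is its term of greatest height.

\subsection{Singular vectors and the frozen limit}

Under the Cartan rule there are surjections
\[
m=m_{\lambda,\nu}:V_\lambda\otimes V_\nu\longrightarrow V_{\lambda+\nu},
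\]
unique up to scalars. We write $\sim$ for equality up to a nonzero scalar.

\begin{defn}\label{def-nondeg}
Let $\beta\in Q_+\setminus0$. A \emph{singular vector of depth $\beta$} for $V_\kappa$ is a family of nonzero maps $\phi_\lambda:V_\kappa\otimes V_\lambda\to V_{\kappa+\lambda-\beta}$, defined for $\lambda\gg0$, such that
\begin{equation}\label{eq-sing}
\phi_{\lambda+\nu}\circ(1\otimes m_{\lambda,\nu})\ \sim\ m\circ(\phi_\lambda\otimes 1_{V_\nu})\qquad\text{for all }\nu\in P_+ .
\end{equation}
The category is \emph{nondegenerate} if, for each $\beta$, the object $V_\kappa$ has no singular vector of depth $\beta$ when $\kappa\gg0$.
\end{defn}

For a reductive group, such a family is an equivariant map $V_\kappa\otimes\cO\to\cO(\kappa-\beta)$ of bundles on the flag variety. This is a second eigenline for a Borel subgroup in $V_\kappa^*$, so there is none. Nondegeneracy is thus a weak form of the Borel--Weil theorem. It is akin to the condition $\chi_1$ of Artin--Zhang \cite{AZ} and to the Borel--Weil property of Hopf algebras studied by Bichon--Riche \cite{BR}.

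At the other extreme is the category $TL_{1,0}$ of \cite[Section 2.4]{KS}, where circles equal one and zigzags equal zero. Its additive Karoubi envelope is the linearized category of $sl(2)$ crystals \cite{AlS}. It satisfies the Cartan rule but is not rigid, and every lower summand of $V_\kappa\otimes V_\lambda$, $\lambda\ge\kappa$, gives a singular vector.

\section{From the Cartan rule to the Weyl character formula}

From now on $\cC$ is a tensor category of moderate growth that satisfies the Cartan rule. Nondegeneracy is not used until Section~\ref{sec-proj}.

\subsection{Modules over the Cartan algebra and characters}

We first build a substitute for representations of a Borel subgroup. The model is the description of sheaves on a quantum flag variety as graded modules modulo torsion \cite{AZ,LR}.

The maps $m$ are associative up to a $3$-cocycle on $P_+$ with values in $\kk^\times$. Since $\Z[P]$ is a localization of $\Z[P_+]$, restriction $H^3(P,\kk^\times)\to H^3(P_+,\kk^\times)$ is bijective. So, after rescaling the maps $m$,
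\[
A=\bigoplus_{\lambda\in P_+}V_\lambda\boxtimes\kk_\lambda
\]
is an associative ind-algebra in $\cC\boxtimes\mathrm{Vec}_P^\omega$ for a suitable $3$-cocycle $\omega$ on $P$. By a \emph{module} we mean a right $A$-module whose graded components $M_\lambda$, $\lambda\in P$, lie in $\cC$. It has action maps $M_\lambda\otimes V_\nu\to M_{\lambda+\nu}$.

Tensoring on the left gives exact functors $X\otimes-$ and shifts $M(\mu)_\lambda=M_{\lambda+\mu}$, which commute with each other. Shifts change the action maps only by nonzero scalars, and $X^*\otimes-$ is biadjoint to $X\otimes-$.

Take the Serre quotient by the modules that vanish for $\lambda\gg0$. Its morphisms are homomorphisms defined for $\lambda\gg0$. Let $\cO$ be the image of $A$, and put $\cV_\kappa=V_\kappa\otimes\cO$. The objects $\cO(\mu)$ are pairwise nonisomorphic, and they are simple because the maps $m$ are onto. Let $\cM$ be the abelian category of objects of finite length all of whose composition factors have this form. For $M\in\cM$ let $M[\mu]$ be the multiplicity of $\cO(\mu)$, and call $\mu$ a \emph{weight} of $M$ if $M[\mu]\neq0$. Put $\ch M=\sum M[\mu]e^\mu$.

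\begin{prop}\label{prop-char}
Each $X\otimes\cO$ lies in $\cM$, and $\ch X=\ch(X\otimes\cO)$ defines an injective ring homomorphism $K\to\Z[P]$. Write $X[\mu]$ for the coefficients of $\ch X$. Then $X^*[\mu]=X[-\mu]$, and
\begin{equation}\label{eq-stable}
X\otimes V_\lambda\cong\bigoplus_\mu V_{\lambda+\mu}^{\oplus X[\mu]}\qquad\text{for }\lambda\gg0 .
\end{equation}
The character of $V_\lambda$ has the form $\chi_\lambda=\sum_{\beta\in Q_+}c_\lambda(\beta)e^{\lambda-\beta}$ with $c_\lambda(0)=1$. For each $\beta$, the number $c_\lambda(\beta)$ takes a constant value $c(\beta)$ for $\lambda\gg0$.
\end{prop}

\begin{proof}
Put $Z=X^*\otimes X$. For $n$ a power of two, the Cauchy--Schwarz inequality gives
\[
(XV_\lambda,XV_\lambda)^n\le(Z^nV_\lambda,V_\lambda)=(Z^n,V_\lambda V_\lambda^*)\le\len(Z^{\otimes n})\len(V_\lambda\otimes V_\lambda^*).
\]
Taking $n$-th roots shows that $\len(X\otimes V_\lambda)$ is bounded independently of $\lambda$. If $V_{\lambda+\mu}$ occurs in $V_\kappa\otimes V_\lambda$ and $V_\kappa^*=V_{\kappa^*}$, the Cartan rule and duality give $-\kappa^*\le\mu\le\kappa$. So only finitely many $\mu$ occur for a given $X$.

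By the Cartan rule, in any module the summands $V_{\lambda+\mu}\subset M_\lambda$ with $\xi(\mu)\le a$ form a submodule. For $M=X\otimes A$ this gives a finite filtration. The subquotient belonging to $\mu$ has components $H_\lambda\otimes V_{\lambda+\mu}$, with $H_\lambda$ vector spaces. Its action maps are those of $A(\mu)$ tensored with linear \emph{transition maps} $H_\lambda\to H_{\lambda+\nu}$, which form a direct system. The dimensions are bounded, so the limit $H_\infty$ is finite-dimensional and $H_\lambda\to H_\infty$ is onto for $\lambda\gg0$. For the moment, define $X[\mu]=\dim H_\infty$. Then
\begin{equation}\label{eq-ineq}
X[\mu]\le (XV_\lambda,V_{\lambda+\mu})\qquad\text{for }\lambda\gg0 .
\end{equation}

Call a module negligible if each of its components is killed by some $V_\nu$. These modules form a Serre subcategory, stable under shifts and under the functors $X\otimes-$. In the quotient by it the $A(\mu)$ are still simple and distinct. There $X\otimes A$ has finite length, with $A(\mu)$ occurring $X[\mu]$ times. Hence $\ch X=\sum X[\mu]e^\mu$ is a ring homomorphism. The top subquotient of $V_\lambda\otimes A$ has one-dimensional spaces $H$ and nonzero transition maps. So $\chi_\lambda$ has the stated form, and $\ch$ is injective.

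Put $n_{\kappa,\lambda}(\beta)=(V_\kappa V_\lambda,V_{\kappa+\lambda-\beta})$. We show by induction on $\xi(\beta)$ that $c_\lambda(\beta)$ is constant for $\lambda\gg0$, and that for each $\kappa$ we have $n_{\kappa,\lambda}(\beta)=c_\kappa(\beta)$ for $\lambda\gg0$. This is clear for $\beta=0$. Multiplicativity of $\ch$ gives
\[
\sum_\gamma c_\kappa(\gamma)\,c_\lambda(\beta-\gamma)=\sum_\gamma n_{\kappa,\lambda}(\gamma)\,c_{\kappa+\lambda-\gamma}(\beta-\gamma).
\]
For $\lambda\gg0$ the terms with $\gamma\ne0,\beta$ cancel by induction. By \eqref{eq-ineq}, what remains is
\[
c_\lambda(\beta)-c_{\lambda+\kappa}(\beta)=n_{\kappa,\lambda}(\beta)-c_\kappa(\beta)\ge0 .
\]
Let $\kappa$ run over the generators of $P_+$. We see that the nonnegative integer $c_\lambda(\beta)$ is nonincreasing on a translate of $P_+$, so it is constant on a smaller translate. The same identity now gives the second claim for every $\kappa$.

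This proves \eqref{eq-stable}, and $X^*[\mu]=X[-\mu]$ follows by duality. It also shows that $H_\lambda\to H_\infty$ is bijective for $\lambda\gg0$. So $X\otimes\cO$ lies in $\cM$ and has character $\ch X$.
\end{proof}

We identify $K$ with its image in $\Z[P]$. The filtration in the proof exists on every $M\in\cM$, and its transition maps are bijective for $\lambda\gg0$. We record three consequences.
\begin{enumerate}
\item[(M1)] $M$ has a canonical quotient $M_{\ge a}$ that carries exactly its weights of height at least $a$. If $\mu$ is the weight of greatest height, then $\cO(\mu)$ is a quotient of $M$.
\item[(M2)] Let $\lambda$ lie in a translate of $P_+$ on which the transition maps of $M$ are bijective. A nonzero map $V_\kappa\to M_\lambda$ extends to a morphism $\cV_\kappa(-\lambda)\to M$ whose image has $\kappa-\lambda$ as a weight. Hence $M$ is a quotient of a finite sum of shifts of objects $\cV_\kappa$.
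\item[(M3)] $V_\kappa$ has a singular vector of depth $\beta$ if and only if $\Hom(\cV_\kappa,\cO(\kappa-\beta))\ne0$. Indeed, \eqref{eq-sing} says that the kernels of the $\phi_\lambda$ form a submodule with quotient $\cO(\kappa-\beta)$.
\end{enumerate}

\subsection{The Weyl group}

The ring $K$ is generated by the $\chi_\kappa$ with $\kappa$ a generator of $P_+$, so it is Noetherian. Let $E\subset L$ be the fraction fields of $K\subset\Z[P]$. Characters with linearly independent top exponents are algebraically independent, so $L/E$ is finite and $E\otimes_K\Z[P]=L$.

We embed $L$ in the field $\widehat L$ of series $\sum a_\mu e^\mu$, $a_\mu\in\Q$, that have finitely many terms above each height. A sequence converges in $\widehat L$ if it stabilizes above each height.

\begin{prop}\label{prop-linear}
Let $f(\lambda)\in L$ be defined for $\lambda\gg0$. Suppose that for each $X\in K$ we have $Xf(\lambda)=\sum_\mu X[\mu]f(\lambda+\mu)$ for $\lambda\gg0$. Then there is an $E$-linear map $\ell_f:L\to L$ with $f(\lambda)=\ell_f(e^\lambda)$ for $\lambda\gg0$.
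\end{prop}

\begin{proof}
Identify functions that agree for $\lambda\gg0$. Those that satisfy the hypothesis then form a module over $E\otimes_K\Z[P]=L$, where $e^\mu$ acts by translation. Choose a basis $e^{\mu_i}$ of $L$ over $E$. For each generator $\kappa$ of $P_+$ write $e^{\kappa+\mu_i}=\sum_j a^\kappa_{ij}e^{\mu_j}$. The finitely many identities
\[
f(\lambda+\kappa+\mu_i)=\sum_j a^\kappa_{ij}f(\lambda+\mu_j)
\]
hold for all $\lambda$ in some translate $\Lambda+P_+$. Define $\ell_f(e^{\Lambda+\mu_i})=f(\Lambda+\mu_i)$. Adding one generator at a time gives $\ell_f(e^{\lambda+\mu_i})=f(\lambda+\mu_i)$ on that translate.
\end{proof}

We will use two classical results.
\begin{itemize}
\item (Choquet--Deny \cite{CD}.) A positive function on $\Z^r$ that is harmonic for a symmetric probability measure with finite generating support is constant.
\item (Kronecker's theorem in several variables; Boyd \cite{Bo}, Smyth \cite{Sm}.) Let $F\neq 0$ be an integer Laurent polynomial such that $\log|F|$ has mean zero on the compact torus. Then $F$ is, up to sign, a monomial times a product of cyclotomic polynomials evaluated at monomials.
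\end{itemize}

\begin{theorem}\label{thm-W}
There is a finite group $W\subset GL(P)$, generated by reflections, such that $D=\R_{\ge0}P_+$ is a closed chamber for $W$ and $E=L^W$. The ring $\Z[P]$ is a finite $K$-module, and $P_+$ contains a translate of $D\cap P$. The series $c=\sum_\beta c(\beta)e^{-\beta}$ lies in $L$, and
\begin{equation}\label{eq-cfun}
\chi_\lambda=\sum_{w\in W}w(c\,e^\lambda)\qquad\text{for }\lambda\gg0 .
\end{equation}
Each $w(c)$ is a Laurent polynomial divided by a product of binomials $1-e^{-\beta}$ with $\xi(\beta)>0$.
\end{theorem}

Thus $c$ plays the role of Harish-Chandra's $c$-function.

\begin{proof}
\emph{Finiteness.} By \eqref{eq-stable}, Proposition~\ref{prop-linear} applies to $\chi_\lambda$, and the resulting map takes values in $E$. So there is $c'\in L^\times$ with $\chi_\lambda=\Tr_{L/E}(c'e^\lambda)$ on a translate of $P_+$. Choose a basis $e^{\mu_i}$ of $L$ over $E$ with all $\mu_i$ in this translate. For $\nu\in P_+$ the ring $K[e^\nu]$ lies in
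\[
\{y\in L:\ \Tr(c'ye^{\mu_i})\in K\text{ for all }i\},
\]
which is a finitely generated $K$-module. So $e^\nu$ is integral over $K$. So is $e^{-\nu}$, because $K$ is stable under $e^\mu\mapsto e^{-\mu}$. Hence $\Z[P]$ is finite over $K$.

\emph{Growth.} The numbers $\chi_\lambda(1)$ are positive. Since $V_{\lambda+\kappa}\subset V_\kappa\otimes V_\lambda$ and $V_\lambda\subset V_\kappa^*\otimes V_{\lambda+\kappa}$, the ratio $\chi_{\lambda+\kappa}(1)/\chi_\lambda(1)$ lies between $\chi_\kappa(1)^{-1}$ and $\chi_\kappa(1)$. So for interior $\nu$ every subsequence of the functions $\eta\mapsto\chi_{n\nu+\eta}(1)/\chi_{n\nu}(1)$ has a positive limit point.

Let $X_0$ be the sum of the objects $V_\kappa\oplus V_\kappa^*$ over the generators $\kappa$ of $P_+$. By \eqref{eq-stable}, each limit point is harmonic for the measure $X_0[\mu]/X_0(1)$, so it is constant. Hence $\chi_{n\nu+\eta}(1)$ grows subexponentially in $n$.

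\emph{Conjugates are monomials.} After inverting some nonzero $h\in K$, the ring $\Z[P]$ becomes finite \'etale over $K$ and $c'$ becomes a unit in it. Let $t$ be a point of the compact torus $\Hom(P,S^1)$ with $h(t)\ne0$. Let $t_1,\dots,t_d$ be the points of $\Hom(P,\mathbb C^\times)$ that agree with $t$ on $K$. Then
\[
\chi_\lambda(t)=\sum_j c'(t_j)\,t_j^\lambda\quad\text{for }\lambda\gg0,\qquad c'(t_j)\neq0 .
\]
By linear independence of characters, $t_j^{n\nu}$ is a fixed linear combination of finitely many sequences $\chi_{n\nu+\eta}(t)$ for large $n$. Since $|\chi_\lambda(t)|\le\chi_\lambda(1)$, we get $|t_j^\nu|\le1$ for all interior $\nu$. The set of the $t_j$ is stable under $t'\mapsto 1/\overline{t'}$, because $X(1/\overline{t'})=\overline{X^*(t')}$. So all $t_j$ lie on the compact torus.

The characteristic polynomial $F(y)$ of $e^\mu$ over $E$ has coefficients integral over $K$, so they lie in $\Z[P]$. Its roots at $t$ are the numbers $t_j^\mu$, which have modulus one. By Jensen's formula $\log|F|$ has mean zero. By Kronecker's theorem, each conjugate of $e^\mu$ is a root of unity times $e^{\mu'}$ for some $\mu'\in P\otimes\Q$.

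Thus each $E$-embedding of $L$ into its algebraic closure has the form $e^\mu\mapsto\zeta(\mu)e^{w\mu}$, where $w:P\to P\otimes\Q$ is additive and injective, and $\zeta$ is a character of finite order. The embedding fixes $X_0$, whose nonzero coefficients are positive and whose support generates $P$. So $w$ permutes this support and $\zeta=1$. Therefore $L/E$ is Galois, with group $W\subset GL(P)$.

\emph{Reflections.} This step follows the idea of Reichstein's theorem on initial terms of multiplicative invariants \cite{Re}. The translates under $W$ of the cone
\[
D'=\{\mu\in P\otimes\R:\ \xi(\mu)\ge\xi(w\mu)\text{ for all }w\in W\}
\]
cover the space and have disjoint interiors. Since $\chi_\lambda$ is invariant, $D\subset D'$. The ring $\Z[P]^W$ is a finite $K$-submodule of $E$, so $a\,\Z[P]^W\subset K$ for some nonzero $a\in K$. Top exponents of elements of $K$ lie in $P_+$. Multiplying orbit sums by $a$, we see that $P_+$ contains a translate of $D'\cap P$. Hence $D'=D$, and this cone is rational.

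A facet of $D$ lies in a hyperplane $\xi(\mu)=\xi(w\mu)$ with $w\ne1$, and this hyperplane is spanned by lattice points. Since $\xi$ is injective on $P$, the element $w$ fixes these points, so it is a reflection. The translates of $D$ under the group generated by these reflections already cover the space: for a $W$-invariant metric, a point of an orbit closest to a fixed interior point of $D$ lies in $D$. So this group is $W$, and $D$ is a chamber.

Finally, let $\nu$ be interior. Then $e^{-n\nu}\chi_{n\nu}=\sum_w w(c')e^{n(w\nu-\nu)}$ converges to $c'$ in $\widehat L$, so $c'=c$. Solving \eqref{eq-cfun} for the $w(c)$ at $|W|$ consecutive multiples of $\nu$ introduces only the Vandermonde denominator, a product of differences $e^{w\nu}-e^{w'\nu}$.
\end{proof}

\subsection{Projective covers}\label{sec-proj}

For the rest of this section $\cC$ is nondegenerate. Let $\cM_{\ge a}$ be the Serre subcategory of objects whose weights all have height at least $a$. We first construct truncated Verma modules.

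\begin{prop}\label{prop-proj}
For $a\le\xi(\mu)$, the object $\cO(\mu)$ has a projective cover $\Pi_a(\mu)$ in $\cM_{\ge a}$. Its character is the part of $c\,e^\mu$ of height at least $a$.
\end{prop}

\begin{proof}
Put $R_\kappa=\cV_\kappa(\mu-\kappa)_{\ge a}$. Only finitely many depths are involved. So for $\kappa\gg0$ this object has the stated character, and by (M3) its top, meaning its largest semisimple quotient, is $\cO(\mu)$. Hence $\dim\Hom(R_\kappa,M)\le M[\mu]$ for all $M\in\cM_{\ge a}$. For each fixed $M$, (M2) gives equality for $\kappa\gg0$.

Fix one such $R_{\kappa_0}$. For $\kappa\gg0$, (M2) gives a map $R_\kappa\to R_{\kappa_0}$ whose image has the weight $\mu$. This map is onto, and it is an isomorphism because the characters agree. So $\dim\Hom(R_{\kappa_0},M)=M[\mu]$ for all $M\in\cM_{\ge a}$, and $R_{\kappa_0}$ is projective.
\end{proof}

The objects $I_\kappa(\mu)=V_\kappa^*\otimes\cO(\kappa+\mu)$ approximate injective hulls. We need the approximation to be uniform.

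\begin{prop}\label{prop-inj}
Fix $N\ge0$. For $\kappa\gg0$ the following holds for all $\mu\in P$ and $M\in\cM$: if all weights of $M$ have height at most $\xi(\mu)+N$, then $\dim\Hom(M,I_\kappa(\mu))=M[\mu]$.
\end{prop}

\begin{proof}
Take $\kappa$ such that, whenever $\xi(\beta)\le N$, we have $c_\kappa(\beta)=c(\beta)$ and $V_\kappa$ has no singular vector of depth $\beta$. Since
\[
\Hom(\cO(\mu+\beta),I_\kappa(\mu))=\Hom(\cV_\kappa,\cO(\kappa-\beta)),
\]
left exactness gives $\dim\Hom(M,I_\kappa(\mu))\le M[\mu]$ for all $M$ as in the statement. Equality holds for $M=\Pi_a(\eta)$ with $a\le\xi(\mu)$ and $\xi(\eta)\le\xi(\mu)+N$, where both sides are $c(\eta-\mu)$. If equality holds for the middle term of a short exact sequence, it holds for both ends. Every $M$ in question is a quotient of a sum of such projectives.
\end{proof}

\subsection{Reflecting the $c$-function}

For a reductive group, the kernel of the map from a Verma module onto $V_\lambda$ looks, near a simple reflection of $\lambda$, like another Verma module. We prove a numerical version of this fact. As in the freeness theorems for Hopf algebras \cite{NZ}, the proof counts generators after tensoring.

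Let $T_\lambda$ be the smallest subobject of $\cV_\lambda$ that has $\lambda$ as a weight. It exists because $\cV_\lambda[\lambda]=1$, and its top is $\cO(\lambda)$. Put $N_\lambda=\cV_\lambda/T_\lambda$. By (M1), (M3) and nondegeneracy, for each $B$ all weights of $N_\lambda$ have height less than $\xi(\lambda)-B$ when $\lambda\gg0$.

\begin{prop}\label{prop-T}
For each $X$ and for $\lambda\gg0$,
\[
X\otimes T_\lambda\cong\bigoplus_\mu T_{\lambda+\mu}^{\oplus X[\mu]},\qquad
X\otimes N_\lambda\cong\bigoplus_\mu N_{\lambda+\mu}^{\oplus X[\mu]} .
\]
\end{prop}

\begin{proof}
By \eqref{eq-stable}, both sides of the first formula are subobjects of $X\otimes\cV_\lambda$. Let $a$ be the least height of a weight $\lambda+\mu$ with $X[\mu]\ne0$. The simple quotients of either subobject have height at least $a$. For the left side this holds because a nonzero map $T_\lambda\to X^*\otimes\cO(\eta)$ forces $\lambda$ to be a weight of the target. For $\lambda\gg0$, the quotient of $X\otimes\cV_\lambda$ by either subobject has all its weights of height less than $a$. So each subobject maps to zero in the quotient by the other, and they are equal.
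\end{proof}

Every $E$-linear endomorphism of $L$ is an $L$-linear combination of elements of $W$. So Propositions~\ref{prop-linear} and~\ref{prop-T} give $a_w\in L$ with $\ch N_\lambda=\sum_w a_we^{w\lambda}$ for $\lambda\gg0$. Here $a_1=0$, since $e^{-n\nu}\ch N_{n\nu}$ tends to both $a_1$ and $0$ for interior $\nu$. With \eqref{eq-cfun} we obtain, for $\lambda\gg0$,
\begin{equation}\label{eq-y}
y^0_\lambda:=\ch N_\lambda=\sum_{w\ne1}a_we^{w\lambda},\qquad
y^1_\lambda:=c\,e^\lambda-\ch T_\lambda=\sum_{w\ne1}(a_w-w(c))e^{w\lambda}.
\end{equation}

\begin{prop}\label{prop-pos}
Let $s$ be the reflection in a facet of $D$. The series $a_s/c$ and $(a_s-s(c))/c$ in $\widehat L$ have nonnegative integer coefficients.
\end{prop}

\begin{proof}
Put
\[
g^0(\lambda,\mu)=\dim\Hom(N_\lambda,\cO(\mu)),\qquad g^1(\lambda,\mu)=\dim\Ext^1_{\cM}(T_\lambda,\cO(\mu)).
\]
For very negative $a$, let $Z_\lambda$ be the kernel of the surjection $\Pi_a(\lambda)\to T_\lambda$. Its character is the part of $y^1_\lambda$ of height at least $a$. For $M\in\cM_{\ge a}$ the map $\Hom(Z_\lambda,M)\to\Ext^1(T_\lambda,M)$ is onto, and it is bijective if $M[\lambda]=0$. In particular,
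\begin{equation}\label{eq-bound}
0\le g^i(\lambda,\mu)\le y^i_\lambda[\mu]\qquad(i=0,1).
\end{equation}

Choose an interior $\nu$ so close in direction to a generic point of the facet that $\xi(s\nu)>\xi(w\nu)$ for all $w\ne1,s$. Fix $i$, and let $y=a_s$ if $i=0$ and $y=a_s-s(c)$ if $i=1$. For each $\eta\in P$ and $\lambda=n\nu+\eta$, formula \eqref{eq-y} shows that $e^{-s\lambda}y^i_\lambda\to y$ as $n\to\infty$. By \eqref{eq-bound} and a diagonal argument, there is a subsequence of $n$ along which all the limits
\[
g_\eta(\theta)=\lim\, g^i\bigl(n\nu+\eta,\ s(n\nu+\eta)+\theta\bigr),\qquad\eta,\theta\in P,
\]
exist. They are integers between $0$ and $y[\theta]$.

Fix $\theta$. Choose $N\ge0$ so that $y$ has no terms of height above $\xi(\theta)+N$, and then $\kappa$ as in the proof of Proposition~\ref{prop-inj}. These choices do not depend on $\eta$. Put $\lambda=n\nu+\eta$ and $\mu=s\lambda+\theta$, and take $a\le\xi(\mu)$. For large $n$, Proposition~\ref{prop-inj} applies to $N_\lambda$ if $i=0$ and to $Z_\lambda$ if $i=1$. Also $I_\kappa(\mu)[\lambda]=0$, since $\xi(\lambda-\mu)\to\infty$. So in the two cases
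\[
y^0_\lambda[\mu]=\dim\Hom(N_\lambda,I_\kappa(\mu)),\qquad y^1_\lambda[\mu]=\dim\Ext^1(T_\lambda,I_\kappa(\mu)).
\]
Move $V_\kappa^*$ to the other side by adjunction and apply Proposition~\ref{prop-T}. This gives
\[
y^i_\lambda[\mu]=\sum_\gamma\chi_\kappa[\gamma]\,g^i(\lambda+\gamma,\mu+\kappa).
\]
Substitute $\gamma=s(\kappa-\beta)$. Since $\chi_\kappa$ is $W$-invariant, $\chi_\kappa[\gamma]=c_\kappa(\beta)$. Moreover $\mu+\kappa=s(\lambda+\gamma)+\theta+\beta$. In the limit the terms with $\xi(\beta)>N$ vanish, and in the others $c_\kappa(\beta)=c(\beta)$. Renaming $\eta+s\kappa$ as $\eta$, we find
\[
y[\theta]=\sum_{\beta\in Q_+}c(\beta)\,g_{\eta-s\beta}(\theta+\beta)\qquad\text{for all }\eta,\theta\in P .
\]
The number $g_\eta(\theta)$ vanishes unless $\theta\in\supp y$. Since $c(0)=1$, descending induction on the height of $\theta\in\supp y$ shows that it does not depend on $\eta$. The last formula then says that $y=c\sum_\theta g_0(\theta)e^\theta$.
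\end{proof}

\begin{cor}\label{cor-mon}
For every $w\in W$, the ratio $w(c)/c$ is a monomial up to sign.
\end{cor}

\begin{proof}
It suffices to treat the reflection $s$ in a facet. We first show that one of the series $\pm s(c)/c$ has nonnegative integer coefficients. If $a_s=0$, this is Proposition~\ref{prop-pos}.

Suppose $a_s\neq0$. Since $a_s/c$ and $c$ have nonnegative coefficients, $\supp a_s$ contains a translate of $\supp c$. Let $c^s$ be the formal sum $\sum c(\beta)e^{-s\beta}$. From $\ch N_\lambda\le\chi_\lambda=s(\chi_\lambda)$ we get, in the limit, $a_s\le c^s$ coefficientwise. So $\supp c^s$ contains a translate of $\supp c$. Applying $s$, we see that $\supp c$ contains a translate of $\supp c^s$. Thus $c^s\in\widehat L$, and clearing the denominator of $c$ shows that $c^s=s(c)$. Proposition~\ref{prop-pos} gives $a_s\ge s(c)$, so $a_s=s(c)$. Hence $s(c)/c$ has nonnegative integer coefficients.

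Let $g=\pm s(c)/c$ be the nonnegative series. For $\varepsilon>0$ let $t_\varepsilon$ be the point $e^\mu\mapsto\exp(\varepsilon\xi(\mu))$. By the last statement of Theorem~\ref{thm-W}, the series $c$ and $s(c)$ converge absolutely at $t_\varepsilon$. By positivity so does $g$, with sum $\pm s(c)(t_\varepsilon)/c(t_\varepsilon)$.

For nonzero $f\in\Z[P]$, the order of vanishing of $f(t_\varepsilon)$ at $\varepsilon=0$ equals the order of $f$ at the identity of the torus, because the coordinates of $\xi$ are algebraically independent. This order is the same for $f$ and $s(f)$. So $g(t_\varepsilon)$ stays bounded as $\varepsilon\to0$, and $g$ has finitely many terms. Since $g\cdot s(g)=1$, it is a monomial.
\end{proof}

\subsection{The root datum}

\begin{theorem}[Rigid categorifications are of Lie type]\label{thm-main}
Let $\cC$ be a nondegenerate tensor category of moderate growth that satisfies the Cartan rule. There is a connected complex reductive group $G$, with character lattice $P$ and dominant weights $P_+$, such that $\chi_\lambda$ is the irreducible character of $G$ of highest weight $\lambda$ for every $\lambda\in P_+$. In particular, $\cC$ has the fusion rules of $G$.
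\end{theorem}

\begin{proof}
In Corollary~\ref{cor-mon} the signs form a character $\epsilon$ of $W$ and the exponents form a $1$-cocycle. So there is $\rho\in P\otimes\Q$ with $w(c)=\epsilon(w)e^{w\rho-\rho}c$, and the coset $\rho+P$ is $W$-stable. Put $\Delta(\eta)=\sum_w\epsilon(w)e^{w\eta}$ and $\ell(f)=\sum_w w(cf)$. Then $\ell$ is $K$-linear, and
\begin{equation}\label{eq-ell}
\ell(e^\mu)=c\,e^{-\rho}\Delta(\mu+\rho)\qquad\text{for all }\mu\in P .
\end{equation}
The $K$-module $\Z[P]$ is generated by finitely many monomials. Multiplying them by one monomial, we can move their exponents into any given translate of $P_+$. So \eqref{eq-cfun} gives $\ell(\Z[P])\subset K$.

We claim that $\tau(\mu)=(\ell(e^\mu),1)$ vanishes for all but finitely many $\mu$. By \eqref{eq-ell} we may assume $\mu+\rho\in D$. These $\mu$ lie in a single translate of $P_+$, by Theorem~\ref{thm-W}. So we can write $1=\sum_jX_je^{\eta_j}$ with $X_j\in K$, in such a way that \eqref{eq-cfun} holds at every $\mu+\eta_j$. Then $\tau(\mu)=\sum_j(\chi_{\mu+\eta_j},X_j^*)$, which proves the claim.

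Put $u=\sum_\mu\tau(\mu)e^\mu\in\Z[P]$. For $Y\in K$,
\begin{equation}\label{eq-u}
(\ell(e^\mu),Y)=(\ell(Y^*e^\mu),1)=(uY)[\mu].
\end{equation}
Take $Y=\chi_\lambda$ and $\mu=\lambda+\theta$, with $\theta$ fixed and $\lambda\gg0$. This gives $(uc)[\theta]=\delta_{\theta,0}$, so $u=1/c$.

Now let $\lambda\in P_+$ be arbitrary. The polynomial $e^\rho u\chi_\lambda$ transforms under $W$ by $\epsilon$ and has top term $e^{\lambda+\rho}$. So $\lambda+\rho\in D$, and $\epsilon$ is trivial on the stabilizer $S$ of $\lambda+\rho$. By \eqref{eq-ell} the top term of $\ell(e^\lambda)$ is $|S|e^\lambda$, so $(\ell(e^\lambda),\chi_\lambda)=|S|$. By \eqref{eq-u} this inner product is $1$. Hence $S=1$, and $\lambda+\rho$ lies in the open chamber $D^\circ$. By \eqref{eq-u} again,
\[
(\ell(e^\lambda),\ell(e^\lambda))=\Delta(\lambda+\rho)[\lambda+\rho]=1 .
\]
So $\ell(e^\lambda)=\chi_\lambda$. The case $\lambda=0$ gives $u=e^{-\rho}\Delta(\rho)$, and therefore
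\begin{equation}\label{eq-weyl}
\chi_\lambda=\Delta(\lambda+\rho)/\Delta(\rho)\qquad\text{for all }\lambda\in P_+ .
\end{equation}
Conversely, if $\mu+\rho\in D^\circ$, then $\ell(e^\mu)\in K$ has top exponent $\mu$, so $\mu\in P_+$. Since $\rho\in D^\circ$, we conclude that
\begin{equation}\label{eq-dom}
P_+=\{\mu\in P:\ \mu+\rho\in D^\circ\}=D\cap P .
\end{equation}

It remains to find the roots. Write a reflection of $W$ as $\mu\mapsto\mu-\langle a^\vee,\mu\rangle a$, with $a^\vee$ primitive in the dual lattice and positive on $D^\circ$. Then $a\in P$ and $\langle a^\vee,a\rangle=2$. Since $\langle a^\vee,\rho\rangle a\in P$, we have $\langle a^\vee,\rho\rangle\in\frac12\Z$. Put
\[
(\alpha,\alpha^\vee)=\begin{cases}(a,\ a^\vee)&\text{if }\langle a^\vee,\rho\rangle\in\Z,\\ (a/2,\ 2a^\vee)&\text{otherwise.}\end{cases}
\]
In both cases $\alpha\in P$. The rule depends only on the $W$-stable coset $\rho+P$. So the pairs $\pm(\alpha,\alpha^\vee)$ form a reduced root datum with Weyl group $W$. Let $G$ be the corresponding group.

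For the reflection in a facet of $D$, choose $\mu\in P$ with $\langle a^\vee,\mu\rangle=-1$ that lies far on the positive side of all other facets. Then \eqref{eq-dom} gives $0<\langle a^\vee,\rho\rangle\le1$. Hence $\langle\alpha^\vee,\rho\rangle=1$ for every simple root $\alpha$, and $\rho$ differs from half the sum of the positive roots by a $W$-invariant vector.

Since $\rho-w\rho$ is a sum of as many positive roots as the length of $w$, the coefficient of $e^{-\alpha}$ in $c=e^\rho/\Delta(\rho)$ is $-\epsilon(s_\alpha)$ for simple $\alpha$. This coefficient is nonnegative, so $\epsilon$ is the sign character. Thus \eqref{eq-weyl} is the Weyl character formula for $G$.
\end{proof}

Every $G$ occurs, since its own representation category satisfies the hypotheses.

\section{Braided categories, one variable and more}\label{sec-more}

\subsection{Braided categories}

When $\cC$ has a braiding, nondegeneracy follows from the other hypotheses.

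\begin{theorem}
A braided tensor category of moderate growth that satisfies the Cartan rule is nondegenerate. Hence it has the fusion rules of a connected reductive group.
\end{theorem}

\begin{proof}
We use induction on the height of the depth $\beta$. Let $\phi:\cV_\kappa\to\cO(\kappa-\beta)$ be nonzero. For $\nu\in P_+$ consider the surjection
\[
\phi^\nu:\ V_\nu\otimes\cV_\kappa\xrightarrow{\,1\otimes\phi\,}V_\nu\otimes\cO(\kappa-\beta)\longrightarrow\cO(\nu+\kappa-\beta),
\]
and let $\nu*\phi$ be its restriction to the summand $\cV_{\nu+\kappa}$. Then $\nu*(\nu'*\phi)\sim(\nu+\nu')*\phi$.

We claim that $\nu*\phi\neq0$ for every generator $\nu$ of $P_+$, provided $\kappa\gg0$. Put $\eta=\nu+\kappa-\beta$. By induction, $\phi^\nu$ vanishes on all summands $\cV_{\nu+\kappa-\gamma}$ with $\gamma\ne0,\beta$. If also $\nu*\phi=0$, then $\phi^\nu$ is supported on the copies of $\cV_\eta$. So it comes from a homomorphism $V_\nu\otimes V_\kappa\otimes A\to A(\eta)$ defined in all degrees. The adjoint homomorphism is generated by a nonzero map $V_\kappa\to V_\nu^*\otimes V_\eta$. By (M2), applied to $V_\nu^*\otimes\cO$, its image has the weight $\kappa$. But the adjoint of $\phi^\nu$ factors through $\phi$, so its only weight is $\kappa-\beta$. This proves the claim. Iterating, $\nu*\phi\ne0$ for all $\nu\in P_+$.

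Now let $\sigma$ be the braiding, so that $m\sigma\sim m$. Take $\lambda$ and $\nu$ for which $\phi_\lambda$ and $\phi_\nu$ are both defined. On $V_\nu\otimes V_\kappa\otimes V_\lambda$, naturality of $\sigma$ and two uses of \eqref{eq-sing} give
\begin{align*}
m(1\otimes\phi_\lambda)&\sim m(\phi_\lambda\otimes1)\,\sigma_{V_\nu,V_\kappa\otimes V_\lambda}\\
&\sim\phi_{\nu+\lambda}(1\otimes m_{\nu,\lambda})(\sigma_{V_\nu,V_\kappa}\otimes1)
\ \sim\ m\bigl(\phi_\nu\sigma_{V_\nu,V_\kappa}\otimes1\bigr).
\end{align*}
The map $\phi_\nu\sigma_{V_\nu,V_\kappa}$ kills $V_{\nu+\kappa}$, because $\beta\ne0$. So $\nu*\phi=0$, a contradiction.
\end{proof}

\subsection{Categorifications of $\Z[x]$}

Suppose that $K=\Z[x]$ and that the simple objects $V_n$ have monic classes $p_n$ of degree $n$, one for each $n\ge0$. Then the Cartan rule holds with $P_+=Q_+=\N$. Translate the variable so that $X=V_1$ has class $x$.

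By Theorem~\ref{thm-W} we have $W=\{\pm1\}$. So all objects are self-dual, and $\ch X=z+b+z^{-1}$ with $z=e^1$ and $b\in\N$. Multiplication by $x$ is self-adjoint, which gives the recurrence \eqref{eq-rec}. By \eqref{eq-stable}, $b_n=b$ for large $n$.

\begin{prop}\label{prop-dich}
In this situation either $\cC$ is nondegenerate or $\cM$ is semisimple.
\end{prop}

\begin{proof}
Put $g(n,\mu)=\dim\Hom(\cV_n,\cO(\mu))$ and $h_n(M)=\sum_\mu\dim\Hom(\cV_n,M(\mu))$. Write $h_n=h_n(\cO)$, a positive integer. Left exactness and adjunction give, for large $n$,
\begin{equation}\label{eq-h}
h_n(M)\le h_n\len M,\qquad h_n(X\otimes M)=h_{n+1}(M)+b\,h_n(M)+h_{n-1}(M).
\end{equation}
Applied to $X\otimes\cO$, these show that $h_{n+1}+h_{n-1}\le2h_n$. A concave sequence of positive integers is eventually an arithmetic progression, with difference $\delta\ge0$.

It follows that the inequality in \eqref{eq-h} is an equality for $M=X^{\otimes k}\otimes\cO$ once $n$ is large. Equality passes to sums, shifts and quotients. By (M2) it holds for each $M\in\cM$ and all $n$ large enough in terms of $M$. For such $n$, the functor $\Hom(\cV_n,-)$ is exact on every short exact sequence whose middle term is a shift of $M$.

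\emph{The case $\delta>0$.} Let $M$ have top $\cO$. For large $n$, the map from $\cV_n$ onto its top lifts to a surjection
\begin{equation}\label{eq-lift}
\cV_n\longrightarrow\bigoplus_\mu M(\mu)^{\oplus g(n,\mu)} .
\end{equation}
So $h_n\len M\le\chi_n(1)$. By \eqref{eq-rec}, $\chi_n(1)$ is also eventually an arithmetic progression, so $\len M$ is bounded.

Choose $M$ of maximal length. A nonsplit extension of $M$ by a simple subobject would again have top $\cO$, so $M$ is projective. Then \eqref{eq-lift} splits, and it is an isomorphism because it is one on tops. So $\cV_n$ is projective. Hence so are $V_n^*\otimes\cV_n$ and its summand $\cO$, and $\cM$ is semisimple.

\emph{The case $\delta=0$.} Exactness for $M=X\otimes\cO$ gives, for large $n$ and all $\mu$,
\begin{equation}\label{eq-wave}
g(n+1,\mu)+g(n-1,\mu)=g(n,\mu+1)+g(n,\mu-1).
\end{equation}
Hence $(z-z^{-1})\sum_\mu g(n,\mu)z^\mu=z^nf_++z^{-n}f_-$ for fixed Laurent polynomials $f_\pm$. So $g(n,\mu)$ is $2$-periodic in $\mu$ in a range $|\mu|\le n-\mathrm{const}$. Since $h_n$ is bounded, it vanishes there for large $n$. Thus for each $\mu$ only finitely many $g(n,\mu)$ are nonzero. There is therefore a least $\Lambda(\mu)\ge0$ such that all morphisms $\cV_n\to\cO(\mu)$, for all $n$, are given by homomorphisms defined in degrees $\ge\Lambda(\mu)$.

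Coevaluation generates an injective homomorphism $A(-1)\to X\otimes A$, defined in all degrees; its components are adjoint to the maps $m$. The object $V_n\otimes X\otimes\cO$ has a filtration that begins with $\cV_n(-1)$ and has further subquotients $\cV_n^{\oplus b}$ and $\cV_n(1)$. By \eqref{eq-wave}, the functor $\Hom(-,\cO(\mu))$ is exact on this filtration for large $n$. So every morphism $\cV_n(-1)\to\cO(\mu)$ extends to $V_n\otimes X\otimes\cO$.

Such a morphism is zero unless $n>\mu$. Hence $\Lambda(\mu+1)\le\max(\Lambda(\mu)-1,0)$ for large $\mu$, and eventually $\Lambda(\mu)=0$. A homomorphism $V_n\otimes A\to A(\mu)$ is determined by a map $V_n\to V_\mu$. So $g(n,\mu)=0$ for large $\mu$ and $n\ne\mu$, and $\cC$ is nondegenerate.
\end{proof}

\begin{theorem}[Uniqueness of the Chebyshev polynomials]
Let $\cC$ be a tensor category with $K_0(\cC)=\Z[x]$, whose simple objects have monic classes $p_0=1$, $p_1=x$, $p_2,\dots$ with $\deg p_n=n$. Suppose that one of the following holds:
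\begin{enumerate}
\item $\cC$ is unitary;
\item $\cC$ is pivotal of moderate growth, and the dimension of $V_1$ is transcendental over the prime field.
\end{enumerate}
Then either $p_n=\cU_n(x)$ for all $n$, or $p_n=\cU_n(x-1)+\cU_{n-1}(x-1)$ for all $n$.
\end{theorem}

\begin{proof}
The only connected reductive groups with $P_+=\N$ are $SL(2)$ and $SO(3)$. By Theorem~\ref{thm-main} and Proposition~\ref{prop-dich}, it suffices to show that $\cM$ is not semisimple.

Let $d_n\neq0$ be the left dimension of $V_n$, so that $d_n=p_n(d_1)$. On $X\otimes V_n\otimes X$, let $\pi$ and $\pi'$ be the projections onto $V_{n+1}\otimes X$ and $X\otimes V_{n+1}$. Both act as the identity on the unique copy of $V_{n+2}$. Closing up the leftmost strand first gives
\[
\Tr(\pi'\pi)=d_{n+1}^2/d_n .
\]
Suppose $\cM$ is semisimple. Then the summands $V_{n+1}\subset X\otimes V_n$ form a submodule for large $n$. This says that $\pi'\pi$ is the projection onto $V_{n+2}$, so
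\begin{equation}\label{eq-geom}
d_{n+1}^2=d_nd_{n+2}\qquad\text{for large }n.
\end{equation}
By \eqref{eq-rec}, $p_n$ and $p_{n+1}$ are coprime over every field. So $p_{n+1}^2-p_np_{n+2}$ is a nonzero polynomial over the prime field for $n>0$. This excludes \eqref{eq-geom} in case (2).

In case (1) we use the spherical structure with all $d_n\ge1$. The projections are orthogonal, so $\Tr(\pi'\pi)\ge d_{n+2}$ for all $n$. Thus the ratios $r_n=d_{n+1}/d_n$ are nonincreasing. By \eqref{eq-geom} they are eventually equal to a constant $r$, and $r\ge1$. Let $n$ be the least index with $r_n=r$. The recurrence \eqref{eq-rec} at $n$ and at $n+1$ gives
\[
b_n-b_{n+1}=\frac1r-\frac{d_{n-1}}{d_n},\qquad d_{-1}=0.
\]
If $n>0$, the right side lies strictly between $0$ and $1$, while the left side is an integer. If $n=0$, the right side is positive, while the left side is $-b_1\le0$. Both are impossible.
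\end{proof}

One case remains open in one variable and at moderate growth. Any further family of polynomials would have to come from a category that is neither braided nor unitary and has $\cM$ semisimple. Such a category would be rigid, and yet all its large Cartan projections would behave like those of the frozen category $TL_{1,0}$. We have neither constructed nor excluded it.

\begin{thebibliography}{99}

\bibitem{AlS} M.~Alqady and M.~Stroi\'nski. A coboundary Temperley--Lieb category for $\mathfrak{sl}_2$-crystals. Preprint, 2025.

\bibitem{AS} N.~Andruskiewitsch and H.-J. Schneider. A characterization of quantum groups. {\em J. Reine Angew. Math.}, 577:81--104, 2004.

\bibitem{AZ} M.~Artin and J.~J. Zhang. Noncommutative projective schemes. {\em Adv. Math.}, 109:228--287, 1994.

\bibitem{As} R.~Askey. Linearization of the product of orthogonal polynomials. In {\em Problems in Analysis}, pages 131--138. Princeton Univ. Press, 1970.

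\bibitem{BR} J.~Bichon and S.~Riche. Hopf algebras having a dense big cell. arXiv:1307.3567.

\bibitem{Bo} D.~W. Boyd. Kronecker's theorem and Lehmer's problem for polynomials in several variables. {\em J. Number Theory}, 13:116--121, 1981.

\bibitem{CD} G.~Choquet and J.~Deny. Sur l'\'equation de convolution $\mu=\mu*\sigma$. {\em C. R. Acad. Sci. Paris}, 250:799--801, 1960.

\bibitem{De} P.~Deligne. Cat\'egories tensorielles. {\em Mosc. Math. J.}, 2:227--248, 2002.

\bibitem{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, and V.~Ostrik. {\em Tensor Categories}. Amer. Math. Soc., 2015.

\bibitem{EO} P.~Etingof and V.~Ostrik. On semisimplification of tensor categories. arXiv:1801.04409.

\bibitem{FK} J.~Fr\"ohlich and T.~Kerler. {\em Quantum Groups, Quantum Categories and Quantum Field Theory}. Lecture Notes in Math. 1542. Springer, 1993.

\bibitem{KLV} D.~Kazhdan, M.~Larsen, and Y.~Varshavsky. The Tannakian formalism and the Langlands conjectures. arXiv:1006.3864.

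\bibitem{KW} D.~Kazhdan and H.~Wenzl. Reconstructing monoidal categories. {\em Adv. Soviet Math.}, 16(2):111--136, 1993.

\bibitem{KS} M.~Khovanov and R.~Sazdanovi\'c. Diagrammatic categorification of the Chebyshev polynomials of the second kind. arXiv:2003.11664.

\bibitem{LR} V.~A. Lunts and A.~L. Rosenberg. Localization for quantum groups. {\em Selecta Math. (N.S.)}, 5:123--159, 1999.

\bibitem{NZ} W.~D. Nichols and M.~B. Zoeller. A Hopf algebra freeness theorem. {\em Amer. J. Math.}, 111:381--385, 1989.

\bibitem{Re} Z.~Reichstein. SAGBI bases in rings of multiplicative invariants. {\em Comment. Math. Helv.}, 78:185--202, 2003.

\bibitem{Ro} M.~Rosso. Quantum groups and quantum shuffles. {\em Invent. Math.}, 133:399--416, 1998.

\bibitem{Sm} C.~J. Smyth. A Kronecker-type theorem for complex polynomials in several variables. {\em Canad. Math. Bull.}, 24:447--452, 1981.

\bibitem{TW} I.~Tuba and H.~Wenzl. On braided tensor categories of type $BCD$. {\em J. Reine Angew. Math.}, 581:31--69, 2005.

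\end{thebibliography}

\end{document}
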